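\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Gm{\mathbb{G}_m}
\def\rep{\mathcal{R}}
\def\semi{\mathcal{S}}
\def\moduli{\mathcal{M}}
\def\GL{\mathrm{GL}}
\def\src{\mathrm{s}}
\def\tgt{\mathrm{t}}
\def\sst{\text{-sst}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Finiteness of quiver moduli spaces in each dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
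\subjclass[2020]{Primary 14L24; Secondary 14D20, 16G20}
\keywords{quiver moduli, preprojective algebra, reflection functor, Luna slice}

\begin{abstract}
It is proved that in each dimension only finitely many algebraic varieties are moduli spaces of semistable quiver representations. No restriction is imposed on the quiver, the dimension vector, the weight or the characteristic. The number of these varieties in dimension $d$ is $2^{\Theta(d^2)}$. Each of them is realized by a quiver with at most $54d$ vertices and arrows, and in the projective case the dimension vector is bounded explicitly as well. The proof combines a global slice theorem with reflections of graded modules over preprojective algebras.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

King \cite{king} attached a quasi-projective variety $\moduli(Q,\alpha,\theta)$ to a quiver $Q$, a dimension vector $\alpha$ and a weight $\theta$. Infinitely many triples give varieties of the same dimension, but there are many coincidences among these varieties. Domokos \cite{domokos} asked how many projective varieties of dimension $d$ arise in this way, and how large $Q$ and $\alpha$ have to be in order to obtain all of them.

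Finiteness in each dimension has been known for several classes. Domokos and Jo\'o \cite{domokos-joo} proved it in the toric case $\alpha=(1,\dots,1)$. For $\theta=0$ it follows from \cite{blv}, see \cite[Proposition 10.1]{domokos}. The strongest result we know of is \cite[Theorem 2.10]{domokos}, which covers the $\theta$-stable dimension vectors in the fundamental set of $Q$. As a consequence, that paper also treats projective moduli spaces for which $\alpha$ is constant or has entries at most $2$. The general case was left open.

The difficulty is the following. The Weyl group moves every imaginary root into the fundamental set, but a simple reflection acts on moduli spaces of quiver representations only at a sink or a source. An example in \cite[Section 9]{domokos} shows that the known reductions need not reach the fundamental set. For a similar reason, the recent classification of Fano fourfolds from subspace quivers by Belmans and Reineke \cite{belmans-reineke} is carried out under the hypothesis that $\alpha$ can be reflected into that set.

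In this paper we prove finiteness with no hypothesis (Theorem~\ref{thm:finite}). We also determine the order of magnitude of the logarithm of the number of varieties (Theorem~\ref{thm:count}), and bound the data needed to realize them (Theorem~\ref{thm:size}). The bound on the quiver is linear in $d$. The earlier bound \cite[Theorem 2.11]{domokos} was cubic and concerned the fundamental set only.

The main idea is to regard a representation of $Q$ as a graded module over the preprojective algebra, concentrated in degree zero. Graded modules can be reflected at vertices that are neither sinks nor sources. The result may be spread over several degrees, but the moduli space does not change, and the fundamental set is always reached. This alone does not suffice, because the quiver can still be arbitrarily large. So we first remove all divisors from the unstable locus, which amounts to replacing $Q$ by a local quiver. The absence of such divisors then bounds the size of the quiver.

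The tools are adapted from known ones. The reflections are graded versions of those of Lusztig, Maffei and Nakajima \cite{lusztig,maffei,nakajima}; see \cite{sekiya-yamaura} for a treatment in terms of semistable modules. The slice argument follows Luna \cite{luna}, and local quivers are studied in \cite{adriaenssens-lebruyn,domokos-zubkov}. For acyclic quivers this step is akin to passing to a perpendicular category \cite{schofield:semi}. The analysis of the fundamental set refines \cite[Section 5]{domokos}; related combinatorics for Nakajima varieties appears in \cite{lewis-shlykov}.

Section~\ref{sec:prel} fixes notation and states the results. Unstable divisors are removed in Section~\ref{sec:slice}, and the reflections are set up in Section~\ref{sec:reflection}. In Section~\ref{sec:fundamental} we bound the quiver. Section~\ref{sec:products} reduces semistable dimension vectors to stable ones, and Section~\ref{sec:derivation} derives finiteness and the upper bound on the number of varieties. The dimension vector is bounded in Section~\ref{sec:dimvector}. Section~\ref{sec:examples} contains the examples that give the lower bound.

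\section{Preliminaries and main statements}\label{sec:prel}

\subsection{Quivers and their forms}

We work over an algebraically closed field $\F$ of any characteristic. All constants implied by $O(\cdot)$ are absolute. A quiver $Q$ has finite sets $Q_0$ of vertices and $Q_1$ of arrows $a\colon\src a\to\tgt a$. Loops and oriented cycles are allowed, and a loop contributes $2$ to the degree of its vertex. We write $\varepsilon_v$ for the standard basis vectors of $\Z^{Q_0}$, and compare vectors coordinatewise. A dimension vector is \emph{sincere} if all its entries are positive. The Ringel form, the Cartan form and the Tits form are
\begin{gather*}
\langle\gamma,\gamma'\rangle=\sum_{v\in Q_0}\gamma(v)\gamma'(v)-\sum_{a\in Q_1}\gamma(\src a)\gamma'(\tgt a),\\
(\gamma,\gamma')=\langle\gamma,\gamma'\rangle+\langle\gamma',\gamma\rangle,\qquad q(\gamma)=\langle\gamma,\gamma\rangle .
\end{gather*}
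The Ringel form equals $\dim\Hom-\dim\Ext^1$ on representations. The \emph{Weyl group} $W$ is generated by the reflections $s_u(\gamma)=\gamma-(\gamma,\varepsilon_u)\varepsilon_u$ at the loop-free vertices $u$; it preserves $q$. The \emph{fundamental set} $F_Q$ consists of the non-zero $\gamma\ge0$ with connected support such that $(\gamma,\varepsilon_v)\le0$ for all $v$.

\subsection{Moduli spaces}

Let $\rep(Q,\alpha)$ be the space of representations of dimension vector $\alpha$, with the action of $\GL(\alpha)=\prod_v\GL_{\alpha(v)}$. A \emph{weight} is a vector $\theta\in\mathbb{R}^{Q_0}$, viewed as the linear form $\theta(\gamma)=\sum_v\theta(v)\gamma(v)$. We evaluate it on representations through their dimension vectors. A representation $x$ with $\theta(x)=0$ is \emph{$\theta$-semistable} if $\theta(S)\ge0$ for all subrepresentations $S$. It is \emph{$\theta$-stable} if moreover $x\ne0$ and $\theta(S)>0$ for $S\neq0,x$. The vector $\alpha$ is called $\theta$-(semi)stable if it has such a representation. These notions depend only on the signs of $\theta$ on the vectors $0\le\gamma\le\alpha$. So every real weight has the same semistable locus $\rep(Q,\alpha)^{\theta\sst}$ as some integral weight.

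Let $\theta$ be integral. A function $p$ \emph{has weight $\theta$} if $p(gx)=\prod_v\det(g_v)^{\theta(v)}p(x)$. Let $\semi(Q,\alpha,\theta)$ be the graded algebra whose component of degree $n\ge0$ is the space of polynomials of weight $n\theta$, and put $\moduli(Q,\alpha,\theta)=\operatorname{Proj}\semi(Q,\alpha,\theta)$. We use the following results of King \cite{king}. A point $x$ is $\theta$-semistable if and only if some element of positive degree does not vanish at $x$. The variety $\moduli(Q,\alpha,\theta)$ is a good, hence categorical, quotient of the semistable locus. It is normal, and projective over the affine variety $\moduli(Q,\alpha,0)$. Two semistable representations have the same image exactly when they have the same $\theta$-stable composition factors. If $\alpha$ is $\theta$-stable, the dimension is $1-q(\alpha)$.

A \emph{quiver moduli space} is a non-empty variety isomorphic to some $\moduli(Q,\alpha,\theta)$. We may always take $\alpha$ sincere. Disjoint unions of quivers give products of moduli spaces.

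\begin{definition}\label{def:tight}
A weight $\eta$ is \emph{general} if $\eta(\gamma)\neq0$ for all $\gamma\in\Z^{Q_0}$ with $q(\gamma)=1$. A pair $(Q,\alpha)$ with $\alpha$ sincere is \emph{tight} if there is a general weight $\eta$ such that $\alpha$ is $\eta$-stable and the complement of $\rep(Q,\alpha)^{\eta\sst}$ has codimension at least $2$.
\end{definition}

This is a variant of the ample stability of \cite{reineke-schroer}.

\subsection{Statements of the main results}

\begin{theorem}\label{thm:finite}
For every $d$ there are only finitely many quiver moduli spaces of dimension $d$, up to isomorphism.
\end{theorem}

Denote their number by $\nu(d)$, and the number of smooth projective ones by $\nu_{\mathrm{sp}}(d)$.

\begin{theorem}\label{thm:count}
There is an absolute constant $C$ such that
\[2^{(1-o(1))d^2}\le\nu_{\mathrm{sp}}(d)\le\nu(d)\le2^{Cd^2}.\]
\end{theorem}

\begin{theorem}\label{thm:size}
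Let $X$ be a quiver moduli space of dimension $d\ge1$.
\begin{itemize}
\item[(i)] We have $X\cong\moduli(Q,\alpha,\theta)$ for a quiver with $|Q_0|\le54d$ and $|Q_1|\le54d$.
\item[(ii)] If $X$ is projective, we can require in addition that $Q$ is acyclic and $\alpha(v)\le2^{Cd^4}$ for all $v$, where $C$ is an absolute constant.
\end{itemize}
\end{theorem}

\begin{remark}
The linear order in (i) is optimal. Indeed, pullback embeds $\operatorname{Pic}(X)$ in the equivariant Picard group of the semistable locus, which is a quotient of $\Z^{Q_0}$. So $(\mathbb{P}^1)^d$ requires at least $d$ vertices. We do not claim that the constant $54$ or the bound in (ii) is sharp. For non-projective $X$, Theorem~\ref{thm:finite} shows that some bound on $\alpha$ exists, but we give no explicit one.
\end{remark}

The proofs rest on the next three statements, established in Sections~\ref{sec:slice}, \ref{sec:fundamental} and \ref{sec:products} respectively.

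\begin{theorem}\label{thm:tight}
Let $\alpha$ be $\theta$-stable, with $\theta$ integral and $q(\alpha)\le0$. Then there are a tight pair $(Q',\alpha')$ and an integral weight $\theta'$ such that $\alpha'$ is $\theta'$-stable and $\semi(Q,\alpha,\theta)\cong\semi(Q',\alpha',\theta')$ as graded algebras.
\end{theorem}

\begin{theorem}\label{thm:bounding}
Let $(Q,\alpha)$ be tight, with $d=1-q(\alpha)\ge2$. Then $Q$ is connected, the orbit $W\alpha$ contains a sincere vector $\alpha_0\in F_Q$, and
\[|Q_1|\le54(d-1),\qquad \max_v\alpha_0(v)\le18(d-1).\]
\end{theorem}

\begin{proposition}\label{prop:product}
Every quiver moduli space is a product of projective spaces, affine spaces, and varieties $\moduli(Q,\gamma,\theta)$ of dimension at least $2$ with $\gamma$ a $\theta$-stable dimension vector.
\end{proposition}

\section{Removing the unstable divisors}\label{sec:slice}

In this section $\alpha$ is sincere, $\rep=\rep(Q,\alpha)$ and $G=\GL(\alpha)$. We write $\rep_h$ for the set where a polynomial $h$ does not vanish.

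\begin{lemma}\label{lemma:extension}
Let $\eta,\theta$ be integral weights with $\emptyset\ne\rep^{\eta\sst}\subseteq\rep^{\theta\sst}$. Then every regular function $p$ of weight $\theta$ on $\rep^{\eta\sst}$ is a polynomial.
\end{lemma}

\begin{proof}
The natural morphism $\moduli(Q,\alpha,\eta)\to\moduli(Q,\alpha,\theta)$ is projective, since both varieties are projective over $\moduli(Q,\alpha,0)$. Put $\semi=\semi(Q,\alpha,\theta)$ and take $0\neq h\in\semi_m$ with $m\ge1$. Then $p^m/h$ is a regular function on the preimage of the affine open set $\Spec\F[\rep_h]^G$. Hence it is integral over $\F[\rep_h]^G$, and $p$ is regular on $\rep_h$ by normality.

Applying this to finitely many generators of $\semi$ over $\semi_0$, we get $p\semi_j\subseteq\semi_{j+1}$ for all large $j$. So there is a polynomial $h\neq0$ such that $hp^k$ is a polynomial for every $k$. By unique factorization $p$ is a polynomial.
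\end{proof}

The next lemma is a global form of Luna's slice theorem. We give a proof valid in every characteristic.

\begin{lemma}\label{lemma:slice}
Let $f\ne0$ be a homogeneous polynomial of some weight $\sigma$, and put $Y=\rep_f$. Assume $\F[Y]^G=\F[\rep]^G$. Then there is a point $x=\bigoplus_iM_i\otimes\F^{m_i}$ of $Y$ with the following properties.
\begin{itemize}
\item[(i)] We have $\dim\Hom(M_i,M_j)=\delta_{ij}$, so the stabilizer of $x$ is $H=\prod_i\GL_{m_i}$.
\item[(ii)] Let $Q'$ be the quiver with $\dim\Ext^1(M_i,M_j)$ arrows $i\to j$, and let $\alpha'(i)=m_i$. There is an $H$-submodule $L\cong\rep(Q',\alpha')$ of $\rep$ such that
\[\psi\colon G\times_HL\to\rep,\qquad[g,y]\mapsto g(x+y)\]
is an isomorphism onto $Y$.
\item[(iii)] A subrepresentation $(U_i)$ of $y\in L$ gives a subrepresentation $\bigoplus_iM_i\otimes U_i$ of $x+y$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gm$ act on $\rep$ by scaling. The fibre of $Y\to\Spec\F[\rep]^G$ over the vertex of this cone contains a unique closed $G$-orbit $O=Gx$. By uniqueness $O$ is stable under $\Gm$. The point $x$ is $\sigma$-semistable. The direct sum of its composition factors is a limit of $x$ along a one-parameter subgroup on which the character $\sigma$ is trivial. This limit lies in $Y$, and hence in $O$. So $x=\bigoplus M_i\otimes\F^{m_i}$ with pairwise non-isomorphic $\sigma$-stable $M_i$, which gives (i).

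Scaling permutes the isomorphism classes of the $M_i$. It fixes each of them, because $\F^\times$ has no proper subgroup of finite index. Hence there are $k\ge1$ and one-parameter subgroups $\lambda_i$ of the base change groups with $t^k\lambda_i(t)\cdot M_i=M_i$. Put $\lambda=\bigoplus\lambda_i\otimes\mathrm{id}$ and $t*y=t^k\lambda(t)\cdot y$. This linear action of $\Gm$ on $\rep$ fixes $x$ and commutes with $H$.

Write
\[\rep=\bigoplus_{i,j}\rep_{ij}\otimes\Hom(\F^{m_i},\F^{m_j}),\qquad \rep_{ij}=\bigoplus_{a\in Q_1}\Hom(M_{i,\src a},M_{j,\tgt a}).\]
The image of $\operatorname{Lie}G$ under the differential of the orbit map of $x$ has the form $\bigoplus B_{ij}\otimes\Hom(\F^{m_i},\F^{m_j})$, where $\rep_{ij}/B_{ij}=\Ext^1(M_i,M_j)$. The kernel of this differential is $\operatorname{Lie}H$. Choose $*$-stable complements $L_{ij}$ of the $B_{ij}$, and put $L=\bigoplus L_{ij}\otimes\Hom(\F^{m_i},\F^{m_j})$. Then $L\cong\rep(Q',\alpha')$, property (iii) is clear, and $\psi$ is \'etale at $[1,0]$.

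Let $\tilde G=G\times\Gm$ act on $\rep$ by $(g,t)y=t^kg\cdot y$, and on the smooth affine variety $Z=G\times_HL$ by $(g,t)[g',y]=[gg'\lambda(t)^{-1},t*y]$. Then $\psi$ is equivariant and $\F[Y]^{\tilde G}=\F$. The closed orbit $O'=G\times_H\{0\}$ maps bijectively onto $O$. The points at which $\psi$ is not \'etale or $f\circ\psi$ vanishes form a closed $\tilde G$-stable set disjoint from $O'$. Choose $p\in\F[Z]^{\tilde G}$ that vanishes on this set and equals $1$ on $O'$. Then $Z_p\to Y$ is \'etale.

By Zariski's main theorem $Z_p$ is open in the normalization $\bar Z$ of $Y$ in $\F(Z)$. The group $\tilde G$ acts on $\bar Z$. The minimal polynomial over $\F(Y)$ of an invariant in $\F[\bar Z]$ has coefficients in $\F[Y]^{\tilde G}=\F$. So all invariants are constant, and $\bar Z$ has only one closed orbit. Every orbit lying over $O$ is closed, since $\bar Z\to Y$ is finite. Therefore the preimage of $O$ is $O'$, and the closed $\tilde G$-stable set $\bar Z\setminus Z_p$ is empty. In particular $p$ is constant and $Z=\bar Z$. Thus $Z\to Y$ is finite and \'etale, with a single point over $x$. It is an isomorphism.
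\end{proof}

\begin{proofof}{Theorem~\ref{thm:tight}}
We may assume that $\alpha$ is sincere. Since $q(\alpha)\le0$, no $\gamma$ with $q(\gamma)=1$ is proportional to $\alpha$. So there are general weights $\eta$ with $\eta(\alpha)=0$ arbitrarily close to $\theta$. Take one so close that $\theta$-stable points are $\eta$-stable and $\rep^{\eta\sst}\subseteq\rep^{\theta\sst}$.

Let $f$ be an equation for the union of the components of codimension one of $\rep\setminus\rep^{\eta\sst}$. Each component is stable under $G\times\Gm$, so $f$ is homogeneous and has a weight. Put $Y=\rep_f\supseteq\rep^{\eta\sst}$. By Lemma~\ref{lemma:extension}, every regular function on $Y$ of weight $n\theta$, $n\ge0$, is a polynomial. In particular Lemma~\ref{lemma:slice} applies.

Define $\iota\colon\Z^{Q'_0}\to\Z^{Q_0}$ by $\iota(\varepsilon_i)=\underline{\dim}\,M_i$. It preserves the Ringel forms. Hence $\eta'=\eta\circ\iota$ is general. Put $\theta'=\theta\circ\iota$; this is the restriction to $H$ of the character $\theta$. Functions of weight $n\theta$ on $G\times_HL$ correspond to functions of weight $n\theta'$ on $L$. This gives the isomorphism of graded algebras.

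By Lemma~\ref{lemma:slice}(iii), if $x+y$ is stable or semistable for $\theta$ or $\eta$, then $y$ has the same property for $\theta'$ or $\eta'$. So $\alpha'$ is stable for both weights. The set $Y\setminus\rep^{\eta\sst}$ has codimension at least $2$ and is $G$-stable. Therefore the $\eta'$-unstable locus in $L$ has codimension at least $2$.
\end{proofof}

\section{Reflections at arbitrary vertices}\label{sec:reflection}

For each $a\in Q_1$ add an opposite arrow $a^*$, and put $a^{**}=a$, $\deg a=0$ and $\deg a^*=1$. Below, $h$ runs over the arrows of this doubled quiver. A \emph{graded module} $V$ consists of finite dimensional graded spaces $V_v=\bigoplus_{i\in\Z}V_{v,i}$ and linear maps $x_h\colon V_{\src h}\to V_{\tgt h}$, homogeneous of degree $\deg h$, such that
\begin{equation}\label{eq:relation}
\sum_{\tgt h=v}(-1)^{\deg h}x_hx_{h^*}=0\qquad(v\in Q_0).
\end{equation}
Submodules are always graded. Thus $V$ is a representation, subject to relations, of the quiver $\hat Q$ with vertex set $Q_0\times\Z$ and arrows $(\src h,i)\to(\tgt h,i+\deg h)$.

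For a finitely supported vector $\beta$ on $Q_0\times\Z$, its \emph{total vector} is $\bar\beta(v)=\sum_i\beta(v,i)$. Weights of $Q$ are regarded as weights of $\hat Q$ that do not depend on $i$. For $\beta\ge0$ let $\Lambda(\beta)$ be the reduced affine variety of graded modules of dimension vector $\beta$. Let $\moduli(\beta,\theta)$ be the good quotient of $\Lambda(\beta)^{\theta\sst}$ by $\GL(\beta)$. If $\beta$ is the vector $\alpha$ placed in degree $0$, then all $x_{a^*}$ vanish. In this case $\Lambda(\beta)=\rep(Q,\alpha)$ and $\moduli(\beta,\theta)=\moduli(Q,\alpha,\theta)$.

Let $u$ be a loop-free vertex. Put $T=\bigoplus_{\tgt h=u}V_{\src h}$, with $V_{\src h,i}$ placed in degree $i+\deg h$. We have maps
\[V_u\xrightarrow{\ A\ }T\xrightarrow{\ B\ }V_u,\qquad A=(x_{h^*}),\quad B=\big((-1)^{\deg h}x_h\big),\]
of degrees $1$ and $0$. The relation \eqref{eq:relation} at $u$ says that $BA=0$. The relations at the other vertices involve $A$ and $B$ only through $AB$. Define an invertible linear map $r_u$ on graded dimension vectors by
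\[(r_u\beta)(u,i)=\sum_{\tgt h=u}\beta(\src h,i+1-\deg h)-\beta(u,i+1),\]
leaving the other entries unchanged. On total vectors it induces $s_u$.

\begin{lemma}\label{lemma:reflection}
Let $\theta$ be a weight of $Q$ with $\theta(u)\ne0$ and $\Lambda(\beta)^{\theta\sst}\neq\emptyset$. Put $r=r_u$ if $\theta(u)>0$ and $r=r_u^{-1}$ if $\theta(u)<0$. Let $\beta'=r\beta$ and $\theta'=\theta\circ s_u$. Then $\beta'\ge0$, and the following hold.
\begin{itemize}
\item[(i)] There is a bijection between the isomorphism classes in $\Lambda(\beta)^{\theta\sst}$ and those in $\Lambda(\beta')^{\theta'\sst}$. It preserves stability, and its construction depends only on the sign of $\theta(u)$.
\item[(ii)] We have $\moduli(\beta,\theta)\cong\moduli(\beta',\theta')$. If one of the two semistable loci is irreducible, so is the other.
\item[(iii)] Let $\kappa$ be an integral weight of $\hat Q$. If $\Lambda(\beta')^{\theta'\sst}$ has a non-zero, respectively nowhere vanishing, regular function of weight $\kappa$, then $\Lambda(\beta)^{\theta\sst}$ has such a function of weight $\kappa\circ r$.
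\end{itemize}
\end{lemma}

\begin{proof}
The two cases are inverse to each other, so let $\theta(u)>0$. Then $B$ is surjective in a $\theta$-semistable module $V$, and $A'$ is injective in a $\theta'$-semistable module $V'$.

Given $V$ with $B$ surjective, let $V'_u$ be $\ker B$ with degrees lowered by one. Let $A'$ be the inclusion, let $B'=AB\colon T\to V'_u$, and keep all other data. Then $B'A'=0$ and $A'B'=AB$, so $V'$ is a graded module of dimension vector $\beta'$. Conversely, given $V'$ with $A'$ injective, let $V_u=\operatorname{coker}A'$, let $B$ be the projection, and let $A$ be induced by $A'B'$. These constructions are mutually inverse.

For a submodule $S'\subseteq V'$ put $T_S=\bigoplus_{\tgt h=u}S'_{\src h}$. Replacing $S'_u$ by $S_u=B(T_S)$ gives a submodule $S\subseteq V$. Since $S'_u\subseteq T_S\cap\ker B$, we have
\begin{equation}\label{eq:sub1}
\dim S_u\le\dim T_S-\dim S'_u,\quad\text{hence}\quad\theta(S)\le\theta'(S').
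\end{equation}
In the other direction, for a submodule $S\subseteq V$ put $S'_u=T_S\cap\ker B$. This gives a submodule $S'\subseteq V'$. Since $B(T_S)\subseteq S_u$ and $\theta'(u)<0$, we have
\begin{equation}\label{eq:sub2}
\dim S'_u\ge\dim T_S-\dim S_u,\quad\text{hence}\quad\theta'(S')\le\theta(S).
\end{equation}
So $V$ is semistable if and only if $V'$ is. If the two weights in \eqref{eq:sub1} or \eqref{eq:sub2} are equal, then $s_u$ interchanges the total vectors of $S$ and $S'$. In that case $S$ is non-zero and proper exactly when $S'$ is. This proves (i).

Let $Z$ be the variety of pairs of semistable points of $\Lambda(\beta)$ and $\Lambda(\beta')$ that agree away from $u$, satisfy $A'B'=AB$, and make
\[0\to V'_{u,i}\xrightarrow{A'}T_{i+1}\xrightarrow{B}V_{u,i+1}\to0\]
exact for all $i$. Over $\Lambda(\beta)^{\theta\sst}$, it is the bundle of graded frames of the vector bundle $\ker B$. Over $\Lambda(\beta')^{\theta'\sst}$, it is the bundle of graded frames of $\operatorname{coker}A'$. Both are Zariski locally trivial principal bundles with connected groups. So both moduli spaces are the categorical quotient of $Z$ by $\GL(\beta)\times\prod_i\GL(V'_{u,i})$, and (ii) follows.

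The determinant of the $i$th exact sequence is a nowhere vanishing function $\Delta_i$ on $Z$. With a suitable convention it transforms by the character $\det T_{i+1}\cdot(\det V'_{u,i})^{-1}(\det V_{u,i+1})^{-1}$. Multiply a function of weight $\kappa$ on $\Lambda(\beta')^{\theta'\sst}$ by $\prod_i\Delta_i^{\kappa(u,i)}$. The product is invariant under $\prod_i\GL(V'_{u,i})$, so it descends to $\Lambda(\beta)^{\theta\sst}$, where it has weight $\kappa\circ r$. The same argument works in the opposite direction. This proves (iii).
\end{proof}

\begin{corollary}\label{cor:descent}
Let $\alpha$ be stable for some weight, with $q(\alpha)\le0$. There is a product $w=s_{u_l}\cdots s_{u_1}$ such that $\alpha_0=w\alpha\ge0$ satisfies $(\alpha_0,\varepsilon_v)\le0$ for all $v$, and with the following property. For every $\theta$ such that $\alpha$ is $\theta$-stable, Lemma~\ref{lemma:reflection} applies successively at $u_1,\dots,u_l$. Consequently there is a $\beta$ with $\bar\beta=\alpha_0$ such that $\Lambda(\beta)^{\theta_0\sst}$, where $\theta_0=\theta\circ w^{-1}$, is irreducible and contains a stable module, and
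\[\moduli(Q,\alpha,\theta)\cong\moduli(\beta,\theta_0).\]
\end{corollary}

\begin{proof}
Let $V$ be a $\theta$-stable graded module with total vector $\gamma$, where $q(\gamma)\le0$ and $(\gamma,\varepsilon_u)>0$. Then $u$ is loop-free, and $V$ is not supported at $u$ alone. Suppose $\theta(u)=0$. Stability forces $A$ to be injective and $B$ to be surjective. As $BA=0$, we get $\dim T\ge2\dim V_u$, that is, $(\gamma,\varepsilon_u)\le0$. This contradiction shows that $\theta(u)\ne0$. So we may reflect at $u$, and $0\le s_u\gamma\le\gamma$ with $s_u\gamma\ne\gamma$. Starting from $\alpha$, repeat this as long as possible. The choice of the vertices involves only the total vectors.
\end{proof}

\begin{example}
Let $Q$ have two arrows $v_1\to v_3$ and arrows $v_1\to v_2$, $v_3\to v_2$. Take $\alpha=(2,1,3)$ and $\theta=(-2,1,1)$. By \cite[Proposition 9.1]{domokos}, $\alpha$ is $\theta$-stable and cannot be moved into the fundamental set by reflections at sinks and sources. Here one reflection at $v_3$ suffices. It replaces $\F^3$ by a graded space with one-dimensional components in degrees $-1$ and $0$, and the total vector $(2,1,2)$ lies in $F_Q$.
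\end{example}

\section{Tight pairs and the fundamental set}\label{sec:fundamental}

For this section fix a tight pair $(Q,\alpha)$ with $D=-q(\alpha)=d-1\ge1$, and a weight $\eta$ as in Definition~\ref{def:tight}. Since $\alpha$ is sincere and stable, $Q$ is connected. Let $w$ and $\alpha_0$ be as in Corollary~\ref{cor:descent}.

A nowhere vanishing regular function on $\rep(Q,\alpha)^{\eta\sst}$ is constant, by the assumption on the codimension. So Lemma~\ref{lemma:reflection} has the following consequence.

\begin{itemize}
\item[(U)] After any sequence of reflections starting from $(\alpha,\eta)$, the semistable locus is irreducible, and it has no nowhere vanishing regular function whose weight is a non-zero element of $\Z^{Q_0}$.
\end{itemize}

As $\eta$ is general, reflections at all loop-free vertices are available at every stage. If $\alpha_0(v)=0$, the constant function $1$ would have weight $\varepsilon_v$. Hence (U) shows that $\alpha_0$ is sincere, and so $\alpha_0\in F_Q$.

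\begin{lemma}\label{lemma:chain}
Let $u_0,u_1,\dots,u_{k+1}$, $k\ge1$, be a path in the underlying graph of $Q$, where $u_0=u_{k+1}$ is allowed. Suppose that $u_1,\dots,u_k$ have degree $2$ and that $\alpha_0(u_j)=m$ for all $0\le j\le k+1$. Then $k+1\le2m$.
\end{lemma}

\begin{proof}
The reflections at $u_1,\dots,u_k$ fix $\alpha_0$ and generate a finite Weyl group of type $A_k$. After further reflections we therefore reach a semistable locus $\Lambda$, with total vector $\alpha_0$, whose weight is positive at $u_1,\dots,u_k$.

For $V\in\Lambda$ write $V_j=V_{u_j}$. Let $x_j\colon V_j\to V_{j+1}$ and $y_j\colon V_{j+1}\to V_j$, for $0\le j\le k$, be the maps along the path. The relations give $y_jx_j=\pm x_{j-1}y_{j-1}$ for $1\le j\le k$. Define graded subspaces of $V_j$ by
\[I_j=x_{j-1}\cdots x_0(V_0),\qquad J_j=y_j\cdots y_k(V_{k+1}),\]
with $I_0=V_0$ and $J_{k+1}=V_{k+1}$. By definition $x_jI_j=I_{j+1}$ and $y_jJ_{j+1}=J_j$. By the relations $y_jI_{j+1}\subseteq I_j$ and $x_jJ_j\subseteq J_{j+1}$. So the spaces $I_j+J_j$, together with the full spaces at the other vertices, form a submodule. The quotient is supported where the weight is positive, so it is zero by semistability. Thus
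\begin{equation}\label{eq:IJ}
V_j=I_j+J_j\qquad\text{for all }V\in\Lambda\text{ and all }j.
\end{equation}

Since $\Lambda$ is irreducible, there is a $V\in\Lambda$ for which all the dimensions of the $I_j$ and $J_j$ are maximal simultaneously. For this $V$ the sequences $\dim I_j$ and $\dim J_j$ are monotone, with values between $0$ and $m$. Suppose $k+1>2m$. Then for some $0\le j\le k$ we have
\[\dim I_j=\dim I_{j+1}=p,\qquad\dim J_j=\dim J_{j+1}=p'.\]

We claim that $p+p'=m$. For a graded space $U$ put $\delta(U)=\sum_ii\dim U_i$. Let $\ell=\deg x_j$, so that $\deg y_j=1-\ell$. The map $x_j\colon I_j\to I_{j+1}$ is bijective. The map $y_j\colon V_{j+1}/I_{j+1}\to V_j/I_j$ is surjective by \eqref{eq:IJ}, hence bijective. Therefore
\[\delta(V_{j+1})-\delta(V_j)=\ell p-(1-\ell)(m-p)=\ell m+p-m.\]
In the same way $y_j\colon J_{j+1}\to J_j$ and $x_j\colon V_j/J_j\to V_{j+1}/J_{j+1}$ are bijective, whence
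\[\delta(V_{j+1})-\delta(V_j)=\ell(m-p')-(1-\ell)p'=\ell m-p'.\]
The claim follows.

Now let $V\in\Lambda$ be arbitrary. At $j$ and $j+1$ the spaces $I$ and $J$ have dimensions at most $p$ and $p'$. By \eqref{eq:IJ} and the claim, equality holds and the sums are direct. So these spaces form subbundles on $\Lambda$. Taking $x_j$ on $I_j$ and the inverse of $y_j\colon J_{j+1}\to J_j$ on $J_j$, we obtain a linear isomorphism $V_j\to V_{j+1}$. It depends regularly and equivariantly on $V$. Its determinant is a nowhere vanishing function of weight $\varepsilon_{u_{j+1}}-\varepsilon_{u_j}\ne0$. This contradicts (U).
\end{proof}

We introduce some terminology, partly following \cite[Section 5]{domokos}. Put
\[n(v)=\sum_{\tgt h=v}\alpha_0(\src h),\qquad e(v)=-(\alpha_0,\varepsilon_v)=n(v)-2\alpha_0(v)\ge0,\]
where $h$ runs over the doubled quiver. Then $\sum_v\alpha_0(v)e(v)=2D$. Let $Q^-$ be the non-empty set of vertices with $e(v)>0$, and let $Q^+$ be the full subgraph on the other vertices. By \cite[Lemma 5.2]{domokos}, the components of $Q^+$ are Dynkin graphs. A vertex of $Q^+$ is \emph{tied} if it has a neighbour in $Q^-$. A \emph{node} is a vertex that lies in $Q^-$ or has degree at least $3$.

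\begin{lemma}\label{lemma:nodes}
We have $\alpha_0(v)\le18D$ for each node $v$, and $\sum_{v\text{ node}}n(v)\le54D$.
\end{lemma}

\begin{proof}
For $v\in Q^-$ we have $n(v)=2\alpha_0(v)+e(v)\le3\alpha_0(v)e(v)$. So $\sum_{v\in Q^-}n(v)\le6D$. It follows that the values of $\alpha_0$ at the tied vertices add up to at most $6D$.

A node $b\in Q^+$ that is not tied is the unique branch vertex of its Dynkin component. We show that this component has a tied vertex with value at least $m/3$, where $m=\alpha_0(b)$; compare \cite[Lemma 5.7]{domokos}. Follow each of the three arms at $b$ up to its first tied vertex, or up to its end if it has none. Let $L_1\le L_2\le L_3$ be the numbers of edges traversed. Then $L_1=1$, and either $L_2=1$, or $L_2=2$ and $L_3\le4$.

Along the $i$th path $\alpha_0$ is an arithmetic progression from $m$ to $m_i=m-L_it_i$, say. The equation $e(b)=0$ gives $t_1+t_2+t_3=m$. The equation $e=0$ at the last vertex gives $m_i\ge t_i$, that is, $m_i\ge m/(L_i+1)$. Equality holds exactly when this vertex is not tied. If the first or second path ends at a tied vertex, we are done. Otherwise $t_1=m/2$ and $t_2=m/(L_2+1)$. Then either $t_3=0$, or $t_3=m/6$ and $L_3\le4$. In both cases $m_3\ge m/3>t_3$, so the third path ends at a tied vertex with the required value.

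Thus the values at the untied nodes of $Q^+$ add up to at most $18D$. As $n(v)=2\alpha_0(v)$ on $Q^+$, the sum of $n(v)$ over all nodes is at most $6D+2(6D+18D)=54D$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:bounding}}
The nodes cut the graph into \emph{strings} $u_0,\dots,u_{k+1}$, $k\ge0$. The inner vertices of a string have degree $2$ and are not nodes, and each end is a node or a leaf of $Q$ lying in $Q^+$. Along a string $\alpha_0$ is an arithmetic progression. At a leaf in $Q^+$ its value is half of that at the neighbour. We orient each string so that $\alpha_0(u_0)\ge\alpha_0(u_{k+1})$. Then $u_0$ is a node, and Lemma~\ref{lemma:nodes} gives $\alpha_0\le18D$ everywhere.

If the progression is not constant, the string has $k+1\le\alpha_0(u_1)$ edges. If it is constant, both ends are nodes, and $k+1\le\alpha_0(u_1)+\alpha_0(u_k)$ by Lemma~\ref{lemma:chain} (this is trivial for $k=0$). The terms on the right are summands of $n(u_0)$ and $n(u_{k+1})$, and no summand is used twice. Hence $|Q_1|\le\sum_{v\text{ node}}n(v)\le54D$.
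\end{proofof}

The last lemma of this section is needed only for Theorem~\ref{thm:count}. Let $\Gamma$ be the set of vectors $\gamma\le\alpha_0$ that are total vectors of graded modules stable for some weight of $Q$.

\begin{lemma}\label{lemma:walls}
We have $|\Gamma|\le2^{O(d)}$.
\end{lemma}

\begin{proof}
Since $2\alpha_0(v)\le n(v)$, the values of $\gamma$ at the nodes can be chosen in at most $\prod_{v\text{ node}}(\alpha_0(v)+1)\le2^{27D}$ ways. The inner vertices of each string span a root system of type $A$. Discard the $d^{O(1)}$ vectors $\gamma\le\alpha_0$ that are multiples of one of these roots.

For any other $\gamma\in\Gamma$ we can perturb the weight, keeping the module stable, so that it vanishes on none of these roots. Consider a string that is not a single edge between two nodes. By Lemma~\ref{lemma:reflection}, $\gamma$ stays non-negative under every product of reflections at its inner vertices. These products permute the differences $\gamma(u_{j+1})-\gamma(u_j)$ arbitrarily. Putting the negative differences first, we find that
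\[\sum_{j=0}^k|\gamma(u_{j+1})-\gamma(u_j)|\le\gamma(u_0)+\gamma(u_{k+1})\le2\alpha_0(u_0)\le4\alpha_0(u_1).\]
The last inequality holds because $e(u_1)=0$. By Lemma~\ref{lemma:nodes}, the differences along all these strings form an integer vector with at most $54D$ entries, whose absolute values add up to at most $216D$. There are $2^{O(d)}$ such vectors. Together with the values at the nodes they determine $\gamma$.
\end{proof}

\section{Products of quiver moduli spaces}\label{sec:products}

For projective moduli spaces, the decomposition below goes back to \cite{derksen-weyman} and \cite{chindris}; see also \cite[Proposition 2.8]{domokos}. We include a proof that allows oriented cycles and positive characteristic.

\begin{proofof}{Proposition~\ref{prop:product}}
Let $X=\moduli(Q,\alpha,\theta)$. We omit $Q$ and $\theta$ from the notation. For a sequence $\beta_1,\dots,\beta_r$ with sum $\alpha$, let $Z$ be the variety of points of $\rep(\alpha)$ equipped with a flag of subrepresentations whose successive quotients have dimension vectors $\beta_1,\dots,\beta_r$. We use the following facts from \cite[Section 3]{schofield:general}. The variety $Z$ is a vector bundle over a product of flag varieties, and the projection $\pi\colon Z\to\rep(\alpha)$ is projective. For $r=2$ we have $\dim Z-\dim\rep(\alpha)=\langle\beta_1,\beta_2\rangle$, and the kernel of $d\pi$ at $(x,S)$ is $\Hom(S,x/S)$.

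\emph{Step 1.} We choose the sequence so that $\pi$ is surjective and generically \'etale, and each $\beta_i$ is either a stable vector with $q\le0$ or a multiple of a stable vector with $q=1$.

Every semistable representation has a stable subrepresentation. As $\rep(\alpha)$ is irreducible, there is a stable vector $\gamma$ such that every $x\in\rep(\alpha)$ has a subrepresentation of dimension vector $\gamma$. Suppose $q(\gamma)\le0$, and put $\beta_1=\gamma$. There are infinitely many stable representations $S$ of dimension vector $\gamma$. Given a semistable $S'$ of dimension vector $\alpha-\gamma$, we can therefore choose $S$ with $\Hom(S,S')=0$. Then $d\pi$ is injective at $(S\oplus S',S)$.

Suppose $q(\gamma)=1$. The stable representation $E$ of dimension vector $\gamma$ is unique, and $\Ext^1(E,E)=0$. A general $x$ contains $E^m$, where $m=\dim\Hom(E,x)\ge1$, and $\Hom(E^m,x/E^m)=0$. Put $\beta_1=m\gamma$.

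In both cases the map $\pi$ for $(\beta_1,\alpha-\beta_1)$ is surjective and generically \'etale. Continue by induction with $\alpha-\beta_1$.

\emph{Step 2.} Put $Y=\prod_i\moduli(\beta_i)$; the factors with $q(\beta_i)>0$ are points. Let $\mathfrak S$ be the group that permutes the other factors among those with equal $\beta_i$. Direct sum defines a morphism $\varphi\colon Y/\mathfrak S\to X$. It is surjective because $\pi$ is. By the Jordan--H\"older theorem its fibres are finite.

Consider the points of $Y$ whose components with $q(\beta_i)\le0$ are all stable. They are exactly the points whose image has the least possible number of composition factors. Hence $\varphi$ is generically injective, and $\F(Y/\mathfrak S)$ is purely inseparable over $\F(X)$.

The successive quotients define a dominant rational map from $Z$ to $Y$, compatible with the maps to $X$. So $\F(Y/\mathfrak S)\subseteq\F(Z)$, and $\F(Z)$ is separable over $\F(\rep(\alpha))$. Take $z\in\F(Y/\mathfrak S)$. Then $z^k=g/h$, where $k$ is $1$ or a power of the characteristic, and $g,h\in\semi(Q,\alpha,\theta)$ have the same degree. By separability $z\in\F(\rep(\alpha))$. From $(zh)^k=gh^{k-1}$ we see that $zh$ is a polynomial of the same weight as $h$. So $z\in\F(X)$, and $\varphi$ is birational. Since $X$ is normal, Zariski's main theorem shows that $\varphi$ is an isomorphism. Thus $X$ is a product of symmetric powers of varieties $\moduli(\gamma)$ with $\gamma$ stable and $q(\gamma)\le0$.

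\emph{Step 3.} Suppose such a $\gamma$ occurs twice among the $\beta_i$. Then $2\gamma$ is not stable, by the minimality of the number of composition factors. As in Step 1, all representations of dimension vector $2\gamma$ have a subrepresentation of some stable dimension vector $\gamma'\ne2\gamma$. Looking at $S\oplus S$ with $S$ stable shows that $\gamma'=\gamma$. So $\pi$ is surjective for the sequence $(\gamma,\gamma)$, whence $q(\gamma)\ge0$ and $\dim\moduli(\gamma)=1$.

Finally, a moduli space of dimension $1$ is a normal unirational curve, hence an open subset of $\mathbb{P}^1$. Its regular functions are polynomial invariants by Lemma~\ref{lemma:extension}, so its units are constant. It is therefore $\mathbb{P}^1$ or $\mathbb{A}^1$. The symmetric powers of these curves are projective and affine spaces.
\end{proofof}

\section{The derivation of Theorem~\ref{thm:finite}}\label{sec:derivation}

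\begin{proofof}{Theorem~\ref{thm:finite} and of the upper bound in Theorem~\ref{thm:count}}
First let $X=\moduli(Q,\alpha,\theta)$ with $\alpha$ stable and $d\ge2$. By Theorem~\ref{thm:tight} we may assume that $(Q,\alpha)$ is tight. By Corollary~\ref{cor:descent} we have $X\cong\moduli(\beta,\theta_0)$, where $\bar\beta=\alpha_0$ and $\Lambda(\beta)$ contains a $\theta_0$-stable module. We count the possible data.

Theorem~\ref{thm:bounding} leaves $2^{O(d\log d)}$ possibilities for $(Q,\alpha_0)$. A stable module is indecomposable, so the support of $\beta$ is connected in $\hat Q$. After a shift of all degrees it contains $(v_0,0)$, for a fixed vertex $v_0$. The support can be recovered by a search from this vertex. For each vertex found and each arrow incident with it, we record whether the other end belongs to the support. There are at most $18d$ vertices of the support over each $v$, and each of them meets $2\deg(v)$ arrows of $\hat Q$. So the record has $O(d^2)$ bits. Given the support, there are at most $2^{\sum_v\alpha_0(v)}=2^{O(d^2)}$ choices for $\beta$.

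The variety $\moduli(\beta,\theta_0)$ is the categorical quotient of the semistable locus, so it depends only on that locus. We claim that the locus is determined by the signs of $\theta_0$ on $\Gamma$. If $V\in\Lambda(\beta)$ is unstable, let $\mu<0$ be the minimum of $\theta_0(S)/\dim S$ over its non-zero submodules. A smallest $S$ attaining the minimum is stable for the weight $\theta_0-\mu(1,\dots,1)$. Its total vector thus lies in $\Gamma$, which proves the claim. By Lemma~\ref{lemma:walls} the number of sign patterns is at most $(2|\Gamma|+1)^{|Q_0|}=2^{O(d^2)}$.

So there are at most $2^{O(d^2)}$ varieties in the stable case. By Proposition~\ref{prop:product}, an arbitrary quiver moduli space of dimension $d$ is a product of such varieties and of projective and affine spaces. The dimensions $d_i$ of the factors add up to $d$. There are at most $2^d$ sequences $(d_i)$, and $\sum d_i^2\le d^2$ for each of them.
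\end{proofof}

\begin{proofof}{Theorem~\ref{thm:size}(i)}
By Proposition~\ref{prop:product} and the use of disjoint unions, it suffices to treat each factor. With $\alpha$ constant $1$, the quiver with $m+1$ arrows from one vertex to another gives $\mathbb{P}^m$, and the quiver with one vertex and $m$ loops gives $\mathbb{A}^m$. By Theorems~\ref{thm:tight} and \ref{thm:bounding}, any other factor of dimension $m$ comes from a connected quiver with at most $54(m-1)$ arrows.
\end{proofof}

\section{Bounding the dimension vector}\label{sec:dimvector}

Let $(Q,\alpha)$ be tight, with $Q$ acyclic and $d=1-q(\alpha)\ge2$. Keep $\eta$, $w$ and $\alpha_0$ from Section~\ref{sec:fundamental}, and put $n=|Q_0|=O(d)$. We have no bound on $w$. Nevertheless, the Ringel form transported by $w$ can be bounded. Put $\langle\gamma,\gamma'\rangle_w=\langle w^{-1}\gamma,w^{-1}\gamma'\rangle$.

\begin{lemma}\label{lemma:form}
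The matrix entries of $\langle\ ,\ \rangle_w$ are at most $2^{O(d\log d)}$ in absolute value.
\end{lemma}

\begin{proof}
Choose $x\in\rep(Q,\alpha)$ so general that the dimension vector of each of its subrepresentations occurs in every point of $\rep(Q,\alpha)$. Let $\Sigma$ and $\Sigma^\circ$ be the cones of weights for which $x$ is semistable and stable, respectively. The cone $\Sigma^\circ$ is convex, contains $\eta$, and is dense in $\Sigma$. The cone $\Sigma$ contains the weight of every non-zero polynomial that has a weight. It contains no line: as $Q$ is acyclic, the restrictions of $\alpha$ to successor-closed sets of vertices span $\mathbb{R}^{Q_0}$, and they are dimension vectors of subrepresentations.

By Corollary~\ref{cor:descent} and convexity, the signs occurring in the reflections at $u_1,\dots,u_l$ are the same for all $\theta\in\Sigma^\circ$. So these reflections carry $x$ to a single graded module $V$, which is $\theta\circ w^{-1}$-stable for all $\theta\in\Sigma^\circ$. Let $\Phi$ be the linear map that places a vector of $\Z^{Q_0}$ in degree $0$ and then applies the corresponding maps $r_{u_j}^{\pm1}$. Then $\overline{\Phi\gamma}=w\gamma$, and $V$ has dimension vector $\beta=\Phi\alpha$. Let $\beta_1,\dots,\beta_s$ be the dimension vectors of the non-zero proper submodules of $V$, and put $\gamma_j=w^{-1}\bar\beta_j$. We have two facts.
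\begin{itemize}
\item[(a)] $\theta(\gamma_j)\ge0$ for all $\theta\in\Sigma$ and all $j$.
\item[(b)] If $V$ is semistable for an integral weight $\kappa$ of $\hat Q$, then $\kappa\circ\Phi\in\Sigma$.
\end{itemize}
Fact (a) follows from the density of $\Sigma^\circ$. For (b), some function of weight $k\kappa$, $k\ge1$, does not vanish at $V$. Lemma~\ref{lemma:reflection}(iii) gives a non-zero function of weight $k\kappa\circ\Phi$ on $\rep(Q,\alpha)^{\eta\sst}$. By tightness it is a polynomial.

If an integral weight $\theta$ of $Q$ vanishes on $\alpha_0$ and all the $\bar\beta_j$, then (b) gives $\pm\theta\circ w\in\Sigma$, so $\theta=0$. Hence $\alpha_0$ and the $\bar\beta_j$ span $\mathbb{R}^{Q_0}$.

By (a), (b) and Farkas' lemma, for each $j$ we can write
\[\Phi\gamma_j=t\beta+\sum_it_i\beta_i\quad\text{with }t\in\mathbb{R},\ t_i\ge0,\qquad\text{so}\qquad\bar\beta_j=t\alpha_0+\sum_it_i\bar\beta_i.\]
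The system $\zeta(\alpha_0)=0$, $\zeta(\bar\beta_i)\ge1$ for all $i$, is solved by a multiple of $\eta\circ w^{-1}$. Its coefficients are at most $18d$. By Cramer's rule it has a solution $\zeta$ with entries of absolute value at most $2^{O(d\log d)}$. Applying $\zeta$ to the second equation bounds $\sum t_i$, and then the same equation bounds $t$. So the absolute values of the entries of $\Phi\gamma_j$ add up to at most $2^{O(d\log d)}$.

Consider the following bilinear form on graded dimension vectors:
\[[\xi,\xi']=\sum_{v,i}\xi(v,i)\big(\xi'(v,i)+\xi'(v,i+1)\big)-\sum_{h,i}\xi(\src h,i)\,\xi'(\tgt h,i+\deg h).\]
In degree $0$ it is the Ringel form. It is invariant under each $r_u$. Indeed, write $\xi_i=\xi(u,i)$ and $\tau_i=\sum_{\tgt h=u}\xi(\src h,i-\deg h)$, and similarly for $\xi'$. The terms involving $u$ add up to
\[\sum_i\big((\xi_i-\tau_i)\xi'_i+\xi_i(\xi'_{i+1}-\tau'_{i+1})\big).\]
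This sum is unchanged by the substitution $\xi_i\mapsto\tau_{i+1}-\xi_{i+1}$, $\xi'_i\mapsto\tau'_{i+1}-\xi'_{i+1}$. Therefore $\langle\gamma,\gamma'\rangle=[\Phi\gamma,\Phi\gamma']$.

It follows that $\langle\ ,\ \rangle_w$ is bounded by $2^{O(d\log d)}$ on the spanning set formed by $\alpha_0$ and the $\bar\beta_j$. These vectors have integer entries between $0$ and $18d$. Cramer's rule finishes the proof.
\end{proof}

We recall some standard facts \cite{bgp,kac}. The Coxeter element $c\in W$ is the product of all simple reflections, in an order in which each vertex is a sink when its turn comes. It preserves the Ringel form, and $\langle\gamma,\gamma'\rangle=-\langle\gamma',c\gamma\rangle$. The dimension vector $P$ of the indecomposable projective at $v$ is a real root with $\langle P,\gamma\rangle=\gamma(v)$. Every root is positive or negative, and $g\alpha_0\ge\alpha_0$ for all $g\in W$. In particular, a root orthogonal to $\alpha_0$ is supported on a Dynkin component of $Q^+$, so its entries are at most $6$ in absolute value.

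\begin{lemma}\label{lemma:coxeter}
For some $k\in\Z$, all entries of $c^k\alpha$ are at most $2^{O(d^3\log d)}$.
\end{lemma}

\begin{proof}
Fix a vertex $v$ and put $a_k=(c^k\alpha)(v)$. These are positive integers, as $c^k\alpha\ge\alpha_0$. Replacing $\alpha$ by $c^k\alpha$ and $w$ by $wc^{-k}$ changes neither $\alpha_0$, nor $\langle\ ,\ \rangle_w$, nor $c_w=wcw^{-1}$. So we may assume that $a_0$ is the least of the $a_k$. The form $\langle\ ,\ \rangle_w$ is unimodular and determines $c_w$. By Lemma~\ref{lemma:form}, the entries of $c_w^{\pm1}$ are bounded by $2^{O(d^2\log d)}$.

We have $(\gamma,P)=\gamma(v)-(c\gamma)(v)$. Hence
\[m:=-(\alpha,P)=a_1-a_0\ge0,\qquad(\alpha_0,wcP)=a_{-1}-a_0\ge0.\]
If $m=0$, the root $wP$ is orthogonal to $\alpha_0$, so its entries are bounded by $6$. Suppose $m\ge1$, and let $s_P\in W$ be the reflection in $P$. Then
\[c_w\alpha_0+m\,wcP=wcs_P\alpha\ge\alpha_0,\]
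so $wcP\ge-c_w\alpha_0$. On the other hand, the root $wcP$ is negative or orthogonal to $\alpha_0$, so its entries are at most $6$. In both cases the entries of $wP=c_w^{-1}wcP$ are bounded by $2^{O(d^2\log d)}$. Therefore
\[a_k=\langle wP,c_w^k\alpha_0\rangle_w\le2^{O(d^3\log d)}\qquad\text{for }|k|\le n.\]

In the passage from $c^k\alpha$ to $c^{k+1}\alpha$, the reflection at a vertex $u$ shows that $(c^k\alpha)(u)+(c^{k+1}\alpha)(u)$ is the sum of the current values at the neighbours of $u$. So for each neighbour $u'$ and each $K\ge1$,
\[\max_{|k|\le K-1}(c^k\alpha)(u')\le2\max_{|k|\le K}(c^k\alpha)(u).\]
Since $Q$ is connected, every entry of $\alpha$ is at most $2^n\max_{|k|\le n}a_k$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:size}(ii)}
As in the proof of (i), it suffices to treat a projective factor $\moduli(Q,\alpha,\theta)$ of dimension at least $2$, with $(Q,\alpha)$ tight and $\alpha$ stable. The quiver is acyclic, since the trace along an oriented cycle would be a non-constant regular function.

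Suppose that $u$ is a sink or a source, and that a stable vector $\gamma$ and its image $s_u\gamma$ are sincere. By \cite[Theorem 2.5]{domokos}, reversing the arrows at $u$ and replacing $\gamma$ by $s_u\gamma$ preserves stability and the moduli space, for a suitable new weight. All vectors in $W\alpha$ are sincere, being at least $\alpha_0$. So we may replace $\alpha$ by any $c^k\alpha$ without changing $Q$ or the variety. Now apply Lemma~\ref{lemma:coxeter}.
\end{proofof}

\section{A family of examples}\label{sec:examples}

\begin{proofof}{the lower bound in Theorem~\ref{thm:count}}
Let $n=d+1\ge3$. Let $Q$ have sources $p,p'$ and sinks $v_1,\dots,v_n$, with one arrow from each source to each sink, and let $\alpha$ be constant $1$. Take positive integers $a_1,\dots,a_n$, and write $a(S)=\sum_{i\in S}a_i$. Take an integer $b$ with $0<b<\sum a_i$ that differs from every $a(S)$. Put $\theta(v_i)=a_i$, $\theta(p)=-b$ and $\theta(p')=b-\sum a_i$.

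The monomials of weight $k\theta$ correspond to the lattice points of $k\Pi$, where
\[\Pi=\Big\{z\in\prod_i[0,a_i]\ :\ \sum_iz_i=b\Big\}.\]
So $\moduli(Q,\alpha,\theta)$ is the projective toric variety of the $d$-dimensional polytope $\Pi$. The vertices of $\Pi$ correspond to the pairs $(S,i)$ with $i\notin S$ and $a(S)<b<a(S)+a_i$. Let $e_j$ be the image of the $j$th basis vector in $\Z^n/\Z(1,\dots,1)$. The normal cone at $(S,i)$ is spanned by the $-e_j$ with $j\in S$ and the $e_j$ with $j\notin S\cup\{i\}$. These vectors form a lattice basis, so the variety is smooth.

The $2n$ vectors $\pm e_j$ are distinct. Hence the fan determines the pairs $(S,i)$. It therefore determines the family $\{S:a(S)<b\}$, because all maximal members of this family occur among the pairs.

A Boolean \emph{threshold function} is the indicator function of the intersection of a half-space with $\{0,1\}^n$. Their number $t_n$ satisfies $\log_2t_n\sim n^2$, by a theorem of Zuev \cite{zuev}. After complementing some variables, each non-constant threshold function is given by a family as above. So we obtain at least $(t_n-2)/2^n$ different fans.

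Isomorphic smooth projective toric varieties have isomorphic fans, because the maximal tori of the automorphism group are conjugate \cite{demazure}. An isomorphism from a given fan to another fan of our family is determined by the images of the $d$ generators of one maximal cone. So each variety arises from at most $(2n)^d$ of the fans. We conclude that
\[\nu_{\mathrm{sp}}(d)\ge\frac{t_n-2}{2^n(2n)^d}=2^{(1-o(1))d^2}.\qedhere\]
\end{proofof}

\end{document}
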